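\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{prevhom}{Known results for the shift zero}
\newtheorem*{previnh}{Known results for general shifts}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\lcm}{lcm}

\title{A necessary and sufficient condition in\\ inhomogeneous metric Diophantine approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

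\begin{document}
\maketitle

\begin{abstract}
In 2019, Koukoulopoulos and Maynard proved Catlin's conjecture, which determines for an arbitrary function $\psi$ the Lebesgue measure of
\[
W(\psi,\gamma)=\{x\in[0,1]:\|qx-\gamma\|<\psi(q)\text{ for infinitely many }q\in\mathbb{N}\}
\]
when $\gamma=0$. We give a criterion that holds for every real $\gamma$ and every $\psi$, without monotonicity, decay or Diophantine hypotheses. The measure is zero or one according as
\[
\sum_q \phi_{\psi,\gamma}(q)\frac{\psi(q)}{q}
\]
converges or diverges. Here $\phi_{\psi,\gamma}(q)$ counts the numerators that remain after $q$ has been compared with those denominators $r$ for which $q/r$ has height at most about $\exp((\log\log q)^{60})$. All other overlaps are ignored. This range is best possible up to the exponent $60$. We also show that, for every irrational $\gamma$, it is not enough to compare denominators whose approximation sets are correlated.
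\end{abstract}

\noindent{\small 2020 {\it Mathematics Subject Classification}: 11J83, 11J20, 11K60.}

\noindent{\small{\it Keywords and phrases}: Inhomogeneous approximation, Catlin's conjecture, zero-one law}

\section{Introduction}
\subsection{Background}
Let $\gamma$ be a real number and let $\psi:\mathbb{N}\to[0,1/2]$ be any function. We work on $\T=\mathbb{R}/\Z$ and put
\[
A_q=\{x\in\T:\|qx-\gamma\|<\psi(q)\},\qquad W(\psi,\gamma)=\limsup_{q\to\infty}A_q.
\]
The basic problem is to find the Lebesgue measure $|W(\psi,\gamma)|$. For $\gamma=0$ it has been solved.

\begin{prevhom}\leavevmode
\begin{itemize}
\item Khintchine \cite{Kh}: for non-increasing $\psi$, the measure is zero or one according as $\sum_q\psi(q)$ converges or diverges.
\item Duffin and Schaeffer \cite{DS}: this fails for general $\psi$.
\item Koukoulopoulos and Maynard \cite{KM}: for general $\psi$ the deciding series is the one proposed by Catlin \cite{Ca}, namely
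\begin{equation}\label{catlin}
\sum_q\phi(q)\sup_{m\ge1}\frac{\psi(mq)}{mq}.
\end{equation}
\end{itemize}
\end{prevhom}

For other shifts the literature contains sufficient conditions and counterexamples.

\begin{previnh}\leavevmode
\begin{itemize}
\item Sz\"usz \cite{Sz}: Khintchine's theorem holds for every $\gamma$.
\item Ram\'irez \cite{Ra}: monotonicity cannot be dropped for any $\gamma$. See also \cite{CHPR,HR}.
\item Yu \cite{Yu}: if $\psi(q)\ll q^{-1}(\log\log q)^{-2}$ and $\sum_q\psi(q)=\infty$, then the measure is one for all \emph{tamely Liouville} $\gamma$. This class contains the non-Liouville irrationals.
\item The weak Duffin--Schaeffer conjecture: if $\sum_q\phi(q)\psi(q)/q=\infty$, then the measure is one. This was asked in \cite{Yu}. It was proved for rational $\gamma$ by Beresnevich, Hauke and Velani \cite{BHV}, and for all $\gamma$ in a recent preprint of OpenAI \cite{OAI}. The condition is not necessary.
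\item The version of that conjecture with coprime numerators is false, by Hauke-Treuer, Maynard and Pollington \cite{HMP} and by He and Liao \cite{HL}.
\end{itemize}
\end{previnh}

In dimension two and above the obvious series decides the measure, the last case being due to Allen, Hauke-Treuer and Ram\'irez \cite{AHR}. In dimension one, Yu \cite[Section 1.2]{Yu} named as the ultimate goal a condition on $\psi$ and $\gamma$ that is both necessary and sufficient. We give such a condition here.

\subsection{Results in this paper}
Finitely many values of $\psi$ do not matter, so we assume $\psi(1)=\psi(2)=0$. Write $\delta_q=\psi(q)/q$. The set $A_q$ is the disjoint union of the open arcs $I(q,a)$ with centre $(a+\gamma)/q$ and radius $\delta_q$, for $a$ modulo $q$. Put
\[
h(q,r)=\log\frac{qr}{\gcd(q,r)^2},
\]
and call two distinct integers $q,r\ge3$ \emph{neighbours} if
\begin{equation}\label{nbr}
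h(q,r)\le(\log\log\max\{q,r\})^{60}.
\end{equation}
Thus $q$ has only $\exp(O((\log\log q)^{60}))$ neighbours, and they do not depend on $\psi$ or $\gamma$.

List the support of $\psi$ in order of decreasing $\delta_q$, breaking ties arbitrarily. Going through the list, call $I(q,a)$ \emph{essential} if it meets no essential arc of an earlier neighbour of $q$. Let $\phi_{\psi,\gamma}(q)$ be the number of essential arcs with denominator $q$.

\begin{theorem}[Main theorem I]\label{Main1}
For every $\gamma\in\mathbb{R}$ and every $\psi:\mathbb{N}\to[0,1/2]$,
\[
|W(\psi,\gamma)|=
\begin{cases}
0&\text{if }\sum_q\phi_{\psi,\gamma}(q)\psi(q)/q<\infty,\\
1&\text{if }\sum_q\phi_{\psi,\gamma}(q)\psi(q)/q=\infty.
\end{cases}
\]
\end{theorem}

Catlin's series \eqref{catlin} comes from the same list, by discarding an arc whenever an earlier arc has the same centre. For irrational $\gamma$ no two centres coincide, and overlap with a neighbour takes the place of coincidence. The theorem includes a zero-one law for $W(\psi,\gamma)$, a question studied in \cite{Ra,BHV}.

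As a sample application, the criterion gives in a few lines the theorem of Yu quoted above, under much weaker hypotheses. In particular it covers the Erd\H{o}s--Vaaler condition $\psi(q)=O(1/q)$, which Yu expected to suffice.

\begin{corollary}\label{EV}
Let $C>1$. Suppose that $\|n\gamma\|\ge\exp(-(\log n)^C)$ for all large $n$, and that $\psi(q)\le\exp(-(\log\log q)^{61C})$ for all large $q$. Then $|W(\psi,\gamma)|=1$ if and only if $\sum_q\psi(q)=\infty$.
\end{corollary}

One might hope to compare fewer pairs than in \eqref{nbr}. There are two natural attempts. The first is to lower the exponent. The second is to compare $q$ and $r$ only when
\[
\Delta(q,r)=\lcm(q,r)\max\{\delta_q,\delta_r\}
\]
is bounded, since $|A_q\cap A_r|=|A_q||A_r|(1+O(1/\Delta(q,r)))$.

\begin{theorem}[Main theorem II]\label{Main2}\leavevmode
\begin{enumerate}[(i)]
\item For every $\gamma$, Theorem \ref{Main1} becomes false if the exponent $60$ in \eqref{nbr} is replaced by any $\kappa\in(0,1)$.
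\item For every irrational $\gamma$ there is a function $\psi$ with $|W(\psi,\gamma)|=0$ whose support is a disjoint union of finite sets $S_1,S_2,\dots$ such that
\[
\sum_j\Big|\bigcup_{q\in S_j}A_q\Big|=\infty,\qquad \Delta(q,r)\ge j\quad(q\in S_j,\ r\in S_i,\ i<j).
\]
Consequently Theorem \ref{Main1} becomes false if \eqref{nbr} is replaced by $\Delta(q,r)\le C$, for any constant $C$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{nonrec}
The recursive selection can be avoided. Put $L_j=2^{2^j}$ and call the sets $\{q:L_j<\log q\le L_j^2\}$ \emph{blocks}. Theorem \ref{Main1} also holds with the series
\[
\sum_q\Big|A_q\setminus\bigcup_rA_r\Big|,
\]
where $r$ runs over the smaller neighbours of $q$ in the same block.
\end{remark}

\begin{remark}
The proof of Theorem \ref{Main1} does not use the theorems of \cite{KM} or \cite{OAI}. Nor do we rederive them: that would need a lower bound for our series in terms of Euler's function.
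\end{remark}

Several ingredients have earlier sources. Restricting $\gcd(aB+A,q)$ for a rational approximation $A/B$ of $\gamma$ goes back to Schmidt \cite{Sch}; see also \cite{CT,BHV}. The sparseness of the integers $n$ with $\|n\gamma\|$ small is used in \cite{Yu}, and the two ideas are combined in \cite{AHR}. Lemma \ref{conv} rests on the concentration argument of Green and Walker \cite{GW}, and it is a relative of the tensor kernel lemma in \cite[Section 2]{OAI}. These tools lose powers of logarithms. The two main new steps remove the loss. They are a reflection argument on the Fourier side when $\psi$ is small (Lemma \ref{small}), and the use of random periods for clusters of denominators when $\psi$ is large (Lemma \ref{large}).

\section{Notation}
\begin{itemize}
\item We assume $0\le\gamma<1$. Logarithms are natural. The letter $p$ denotes a prime, $v_p$ is the $p$-adic valuation and $\tau$ is the divisor function.
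\item Given $q$ and $r$, we always write $d=\gcd(q,r)$, $q=ds$ and $r=dt$. Then
\[
h(q,r)=\log st,\qquad\Delta(q,r)=\max\{t\psi(q),s\psi(r)\},\qquad d\min\{\delta_q,\delta_r\}=\frac{\psi(q)\psi(r)}{\Delta(q,r)}.
\]
\item The formula $h(x,y)=\sum_p|v_p(x/y)|\log p$ extends $h$ to a metric on $\mathbb{Q}_{>0}$. A ball of radius $\rho$ has at most $e^{2\rho}$ points.
\item For a finite set $S$ of integers, $\Psi(S)=\sum_{q\in S}\psi(q)$ and $G(S)=\bigcup_{q\in S}A_q$.
\item $\chi_A$ is the indicator function of $A$. For real functions on $\T$, $\langle f,g\rangle=\int fg$.
\item Fractions $A/B$ are in lowest terms with $B\ge1$.
\item The constants in $O(\cdot)$ and $\ll$ are absolute.
\end{itemize}

\section{Preliminary}
\subsection{The second moment method}
The following is immediate from the Cauchy--Schwarz inequality.

\begin{lemma}\label{second}
Let $U,G\subset\T$ be measurable. Let $f\ge0$ be a function, possibly random, that vanishes off $G$. If $u,M>0$ satisfy $\EE\int_Uf\ge uM/2$ and $\EE\int f^2\ll M+M^2$, then $|U\cap G|\gg u^2\min\{1,M\}$.
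\end{lemma}

\subsection{A convolution inequality}
\begin{lemma}\label{conv}
Let $\alpha=100/51$. There is a constant $C$ such that, for all finitely supported $f,g:\mathbb{Q}_{>0}\to[0,\infty)$,
\[
\sum_{\gcd(s,t)=1}\tau(st)^{-C}\Big(\sum_xf(xs/t)g(x)\Big)^\alpha\le\|f\|_\alpha^\alpha\|g\|_\alpha^\alpha .
\]
\end{lemma}
\begin{proof}
First let $f,g\ge0$ be finitely supported on $\Z$, and put $R(k)=\sum_if(i+k)g(i)$. We claim that, for large $C$,
\begin{equation}\label{oneprime}
\sum_k(|k|+1)^{-C}R(k)^\alpha\le\|f\|_\alpha^\alpha\|g\|_\alpha^\alpha .
\end{equation}
Normalise both norms to be $1$. Then $\sum_i(f(i)g(i))^{\alpha/2}\le1$, so $R(0)\le(f(i_0)g(i_0))^{1-\alpha/2}\le1$ for some $i_0$. Write $R(0)^\alpha=1-\epsilon$. It follows that $f(i_0)^\alpha$ and $g(i_0)^\alpha$ are $1-O(\epsilon)$. Let $f',g'$ be obtained by deleting the values at $i_0$. Their $\ell^\alpha$ norms, and hence their $\ell^2$ norms, are $O(\epsilon^{1/\alpha})$. For $k\ne0$ we get
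\[
R(k)\le\|f'\|_2\|g\|_2+\|f\|_2\|g'\|_2\ll\epsilon^{1/\alpha}.
\]
If $C$ is large, the terms $k\neq0$ therefore contribute at most $\epsilon$. This proves \eqref{oneprime}.

We now induct on the number of primes occurring in the supports. Fix one of them, $p$, and let $f_i,g_i$ be the restrictions of $f,g$ to $\{v_p=i\}$. By Minkowski's inequality and the induction hypothesis, the terms with $v_p(s/t)=k$ contribute at most
\[
(|k|+1)^{-C}\Big(\sum_i\|f_{i+k}\|_\alpha\|g_i\|_\alpha\Big)^\alpha.
\]
Summing over $k$ with \eqref{oneprime} completes the induction.
\end{proof}

\subsection{Random divisors}\label{random}
Let $c\in\mathbb{N}$ and $\kappa>0$. The \emph{random divisor} $\fd$ of $c$ with parameter $\kappa$ has independent valuations, with $\PP(v_p(\fd)\le v_p(c)-i)=p^{-\kappa i}$ for $0\le i\le v_p(c)$. Thus
\begin{equation}\label{div}
\PP(\fd\mid n)=(\gcd(n,c)/c)^{\kappa}\qquad(n\in\Z).
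\end{equation}
Define $T_cf(x)=\EE f(x+j/\fd)$, where $j$ is uniform modulo $\fd$. This operator is self-adjoint, preserves non-negativity and has Fourier multiplier \eqref{div}. If $\gcd(c,c')=1$, then $T_{cc'}=T_cT_{c'}$.

\subsection{Some standard estimates}
Let $y\ge4$ and let $\mathcal{P}$ be a set of at most $e^y$ primes. Then $\sum_{p\in\mathcal{P}}p^{-1+1/y}\ll y$, so Rankin's trick gives
\begin{equation}\label{rankin}
\sum_{\substack{n>Y\\ p\mid n\Rightarrow p\in\mathcal{P}}}\frac{\tau(n)}{n}\le Y^{-1/y}e^{O(y)}.
\end{equation}
We also use that $q/\phi(q)$ and $\sum_{p\mid q}(\log p)/p$ are $O(\log\log q)$ for large $q$.

If $G\subset\T$ is a union of $m$ arcs, then $\|\chi_G-\chi_G(\cdot+z)\|_2^2\le2m|z|$. Averaging over $|z|\le1/X$ gives
\begin{equation}\label{tail}
\sum_{|n|>X}|\widehat{\chi_G}(n)|^2\ll m/X.
\end{equation}

\section{Proof of Theorem \ref{Main1}}
The divergence part will follow from the next statement.

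\begin{proposition}\label{key}
Let $A_q^*\subset A_q$ be measurable sets such that $A_q^*\cap A_r^*=\emptyset$ whenever $q,r$ are neighbours in the same block. If $\sum_q|A_q^*|=\infty$, then $|W(\psi,\gamma)|=1$.
\end{proposition}

Fix such sets, and write $\mu(q)=|A_q^*|$ and $\mu(S)=\sum_{q\in S}\mu(q)$. Until Section \ref{final} we work in one block. Fix $u>0$, let $L=L_j$ be large in terms of $u$, and put
\[
\cQ=\{q:L<\log q\le L^2,\ \psi(q)\ge q^{-2}\},\qquad \ell=\log L,\qquad E=\exp(\ell^3),\qquad Z=\exp(\ell^7).
\]
Distinct $q,r\in\cQ$ with $h(q,r)\le\ell^{60}$ are neighbours, and each $q\in\cQ$ has at most $2L^2$ prime factors. Let $U$ be a union of at most $\exp(2\sqrt L)$ arcs with $|U|\ge u$. Our aim is to bound $|U\cap G(\cQ)|$ from below. We call a quantity \emph{negligible} if it is $O(1/L)$.

The letter $\Lambda$ denotes a number with $\ell^{14}\le\Lambda\le2L^2$, and $S$ denotes a subset of $\cQ$ on which $\psi\ge e^{-\Lambda}$. The choice $\Lambda=2L^2$ is always allowed.

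\subsection{A general bound for intersections}
The centres of $I(q,a)$ and $I(r,b)$ differ by $(ta-sb-(s-t)\gamma)/(dst)$. So if these arcs meet, there is an integer $j$, which we call a \emph{label} of the pair, with
\begin{equation}\label{label}
j\equiv ta-sb\pmod{dst},\qquad|j-(s-t)\gamma|<2\Delta(q,r).
\end{equation}
For given $j$ the congruence has exactly $d$ solutions, of the form $(a_0+sk,b_0+tk)$ with $k$ modulo $d$. Each label therefore accounts for measure at most $2\psi(q)\psi(r)/\Delta(q,r)$, and
\begin{equation}\label{overlap}
|A_q\cap A_r|\ll\psi(q)\psi(r)\big(1+1/\Delta(q,r)\big).
\end{equation}

\begin{lemma}[Pair counting lemma]\label{pairs}
Let $0<D\le Z$ and let $\cR$ be a set of positive reduced fractions $s/t$. Let $\lambda$ be the sum of $1/(st)$ over those $s/t\in\cR$ with $s,t\le e^{2\Lambda}$. Then
\[
\sum_{\substack{q,r\in S\\ q/r\in\cR,\ \Delta(q,r)\le D}}\psi(q)\psi(r)\ll\Lambda^{O(1)}\Psi(S)^{1.02}D^{0.98}\lambda^{0.24}.
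\]
\end{lemma}
\begin{proof}
Each pair in the sum has $s,t\le De^\Lambda\le e^{2\Lambda}$ and
\[
\psi(q)\psi(r)\le(\psi(q)\psi(r))^{0.51}(D^2/st)^{0.49}.
\]
Apply H\"older's inequality and Lemma \ref{conv} with $f=g=\psi^{0.51}\chi_S$. This bounds the sum by
\[
\Psi(S)^{1.02}D^{0.98}\Big(\sum_{\substack{s/t\in\cR\\ s,t\le e^{2\Lambda}}}\frac{\tau(st)^{O(1)}}{st}\Big)^{0.49}.
\]
By the Cauchy--Schwarz inequality the last sum is at most $\Lambda^{O(1)}\lambda^{1/2}$. Since $\lambda\ll\Lambda^2$, the result follows.
\end{proof}

\subsection{Rational approximations of the shift}
For a fraction $\xi=A/B$ put $g_\xi(q,a)=\gcd(aB+A,q)$. We say that $I(q,a)$ and $I(r,b)$ are \emph{aligned at} $\xi$ if $(a+\xi)/q=(b+\xi)/r$ in $\T$, that is, if
\begin{equation}\label{aligned}
t(aB+A)\equiv s(bB+A)\pmod{Bdst}.
\end{equation}
This is an equivalence relation on arcs. It holds if the pair has a label $j$ with $jB=(s-t)A$. It implies
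\begin{equation}\label{divides}
s\mid g_\xi(q,a),\qquad t\mid g_\xi(r,b).
\end{equation}

We say that $A/B$ is \emph{attached} to $q\in\cQ$ if
\[
\psi(q)\le1/4,\qquad B\le\psi(q)^{-1/8},\qquad|\gamma-A/B|\le\psi(q)^{7/8}.
\]
At most one fraction is attached to $q$, because $\psi(q)^{1/4}>2\psi(q)^{7/8}$. The values of $\psi(q)$ for which a given fraction is attached form an interval. The fractions that occur for $\psi(q)\in[x^2,x]$ are $x^{1/2}$-separated and lie within $x^{7/8}$ of $\gamma$, so there are at most three of them. Hence only $O(\ell)$ fractions are attached to elements of $\cQ$.

Two arcs with denominators $q\ne r$, where $\psi(q)\le\psi(r)$, are \emph{linked} if they are aligned at a fraction attached to $r$.

\begin{lemma}\label{unlinked}
Let $0<D\le1$. The sum of $|I(q,a)\cap I(r,b)|$ over all pairs of arcs that are not linked, with $q\ne r$ in $S$ and $\Delta(q,r)\le D$, is $\ll\Lambda^{O(1)}\Psi(S)^{1.02}D^{0.01}$.
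\end{lemma}
\begin{proof}
By dyadic summation we may assume $D/2<\Delta(q,r)\le D$. By \eqref{overlap} and Lemma \ref{pairs}, it suffices to show that the contributing ratios $s/t$ satisfy
\begin{equation}\label{sparse}
\lambda\ll\Lambda^2D^{1/8}.
\end{equation}
This is trivial unless $D$ is smaller than a suitable constant, which we assume.

Put $n=s-t\ne0$ and let $j$ be a label, so that $|j-n\gamma|<2D$. If $n$ is confined to a set with $O(HD^{1/8})$ elements in $[-H,H]$ for every $H$, then \eqref{sparse} holds, since $st\ge|n|\min\{s,t\}$. Let $B$ be the least positive integer with $\|B\gamma\|\le4D$. The integers $n$ with $\|n\gamma\|<2D$, including $0$, are $B$-separated. So we are done if $B>D^{-1/8}$.

Suppose that $B\le D^{-1/8}$. Let $A$ be the integer nearest to $B\gamma$, and put $\eta=|\gamma-A/B|$. The fraction $A/B$ is reduced, by the minimality of $B$. There are two kinds of labels.

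If $jB\ne nA$, then $1/B\le2D+|n|\eta$, so $|n|\eta\ge1/(2B)$. Take any $H$ with $H\eta\ge1/(2B)$. Along a residue class modulo $B$, the point $n\gamma$ moves round $\T$ in steps of length $B\eta\le4D$. Hence the number of $|n|\le H$ with $\|n\gamma\|<2D$ is
\[
\ll B(H\eta+1)\frac{D}{B\eta}\ll HBD\le HD^{7/8}.
\]
These ratios satisfy \eqref{sparse}.

If $jB=nA$, then the arcs are aligned at $A/B$. Say $\psi(q)\le\psi(r)$. Since $\psi(r)\le D$, we have $B\le\psi(r)^{-1/8}$. The arcs are not linked, so $\eta>\psi(r)^{7/8}$. But $|n|\eta=|j-n\gamma|<2\psi(r)\max\{s,t\}$. Therefore $|s-t|\le2D^{1/8}\max\{s,t\}$, and these ratios satisfy \eqref{sparse} too.
\end{proof}

\subsection{Admissible weights}
Let $\Xi$ be any set of $O(\ell)$ fractions. The \emph{type} of $I(q,a)$ is the tuple $(g_\xi(q,a))_{\xi\in\Xi}$. The arc and its type are \emph{ordinary} if all the entries are at most $E$. For $g\mid q$, the condition $g\mid aB+A$ allows at most one class of $a$ modulo $g$. So \eqref{rankin}, with $y=3\ell$, shows that
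\begin{equation}\label{ordinary}
\text{the proportion of arcs of $q$ that are not ordinary is at most $\exp(-\ell^2/4)$.}
\end{equation}

For each ordinary type choose a set $P\subset(-\delta_q,\delta_q)$ that is a union of at most $E^5$ intervals. Inside each ordinary arc $I(q,a)$ take the set $(a+\gamma)/q+P$, where $P$ belongs to its type. The indicator function $w_q$ of the union of these sets is called an \emph{admissible weight} for $q$.

\begin{lemma}\label{weights}
Let $w_q,w_r$ be admissible weights for $q,r\in\cQ$.
\begin{enumerate}[(a)]
\item If $\Delta(q,r)\ge Z$, then $\langle w_q,w_r\rangle\le\int w_q\int w_r+O(e^{-\ell^2}\psi(q)\psi(r))$.
\item We have $\int_Uw_q\ge|U|\int w_q-O(e^{-\ell^2}\psi(q))$.
\item If $c\mid q$, $\gcd(c,q/c)=1$ and $T_c$ has parameter $\kappa\le\ell^{-5}$, then $T_cw_q\ge w_q/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $\exp(O(\ell^4))$ ordinary types. Fix one that occurs, and let $g\le\exp(O(\ell^4))$ be the least common multiple of its entries $g_\xi$. The conditions $g_\xi\mid aB+A$ define one class modulo $g$. An element of this class has a different type exactly when $pg_\xi\mid\gcd(aB+A,q)$ for some $p$ and $\xi$. Since the type occurs, this requires $v_p(g_\xi)=v_p(g)$. So the numerators of our type are obtained from the class by removing, for each $p$ with $pg\mid q$, at most $|\Xi|$ classes modulo $pg$.

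Inside the class, the removals for different primes are independent events, and their probabilities have sum $O(\ell^2)$. Truncate inclusion--exclusion at an even level $k\in[\ell^5,2\ell^5]$. We get a majorant whose mean is too large by at most $O(\ell^2)^{k+1}/(k+1)!\le\exp(-\ell^5)$. It is a signed sum of $\exp(O(\ell^6))$ indicators of classes to moduli dividing $q$.

Summing over the types gives a function $w_q^+\ge w_q$ with $\int(w_q^+-w_q)\le e^{-\ell^2}\psi(q)$. It is a signed sum of $\exp(O(\ell^6))$ indicators of sets $I+q'^{-1}\Z$, where $q'\mid q$ and $I$ is an interval of length at most $2\delta_q$. Counting the points of $\lcm(q',r')^{-1}\Z$ in an interval gives, in $\T$,
\[
|(I+q'^{-1}\Z)\cap(J+r'^{-1}\Z)|=q'r'|I||J|+O\big(\gcd(q',r')\min\{|I|,|J|\}\big).
\]
For the terms of $w_q^+$ and $w_r^+$ the error is $O(\psi(q)\psi(r)/\Delta(q,r))$, and (a) follows. Taking $r'=1$ and letting $J$ run over the arcs of $U$ gives (b), since $q>e^L$.

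For (c), it suffices to show that the random translation defining $T_c$ preserves the type of an ordinary arc with probability at least $1/2$. This translation is a sum of independent ones, one for each $p\mid c$. The translation for $p$ adds to $a$ a uniformly random multiple of $q/p^{v_p(\fd)}$, and affects only the $p$-part of the type. Put $v=v_p(q)$ and $i=v_p(g)$. There are three cases.
\begin{itemize}
\item If $v_p(\fd)=0$ or $v_p(\fd)<v-i$, the type does not change.
\item The event $v_p(\fd)>v-i$ has probability at most $\kappa i\log p$.
\item The event $v_p(\fd)=v-i\ge1$ has probability at most $\kappa\log p$. Given it, $a$ is unchanged modulo $p^i$ and its next digit is uniform. The type then changes with probability at most $|\Xi|/p$.
\end{itemize}
The total probability of a change is at most $\kappa\log g+\kappa|\Xi|\sum_{p\mid q}(\log p)/p\ll\kappa\ell^4$.
\end{proof}

\subsection{Reducing the total mass}
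\begin{lemma}\label{mass}
There is an absolute constant $C_1\ge2$ such that $|U\cap G(S)|\gg u^2$ whenever $\Psi(S)\ge\Lambda^{C_1}$.
\end{lemma}
\begin{proof}
After passing to a subset, we may assume that $\Psi=\Psi(S)$ lies in $[\Lambda^{C_1-1},2\Lambda^{C_1-1}]$, and that no fraction other than a single $\xi=A/B$ is attached to any element of $S$. If none is attached, take $\xi=0/1$. Let $\Xi=\{\xi\}$. Call a prime \emph{big} if it exceeds $\Lambda^2$.

Let $w_q$ be the indicator of the union of those arcs for which $g_\xi(q,a)$ is at most $\Lambda^6$ and has no big prime factor. This weight is admissible. The logarithm of the $\Lambda^2$-smooth part of $g_\xi(q,a)$ has mean at most $\sum_{p\le\Lambda^2}(\log p)/(p-1)\le3\log\Lambda$. By Markov's inequality and the Chinese remainder theorem,
\[
\int w_q\ge\theta_q\psi(q),\qquad\text{where }\ \theta_q=\prod_{\substack{p\mid q,\ p\nmid B\\ p\text{ big}}}(1-1/p)\gg1/\ell .
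\]
Put $f=\sum_{q\in S}w_q$ and $M=\int f\gg\Psi/\ell$. We split $\int f^2$ into four parts. The exponents $O(1)$ below do not depend on $C_1$.

Retained arcs that are aligned at $\xi$ have $s,t\le\Lambda^6$, by \eqref{divides}. Including the diagonal, they contribute $O(\Lambda^{12}\Psi)$. The other pairs of arcs with $\Delta(q,r)\le1$ contribute $\ll\Lambda^{O(1)}\Psi^{1.02}$, by Lemma \ref{unlinked}. The pairs with $\Delta(q,r)\ge Z$ contribute $O(M^2)$, by Lemma \ref{weights}(a).

It remains to consider $1<\Delta(q,r)<Z$ and labels $j$ with $J=jB-(s-t)A\ne0$. Here $\log|stJ|\ll\Lambda$, so the big primes dividing $stJ$ have a bounded sum of reciprocals. Let $p$ be big, with $p\mid d$ and $p\nmid BstJ$. Among the pairs $(a,b)=(a_0+sk,b_0+tk)$ with label $j$, the conditions $p\mid aB+A$ and $p\mid bB+A$ each define one class of $k$ modulo $p$. These classes differ, because $t(aB+A)-s(bB+A)\equiv J\pmod p$. So both arcs are retained for a proportion $O(\theta_q\theta_r)$ of the pairs. Summing over the $O(\Delta(q,r))$ labels gives $O(\theta_q\theta_r\psi(q)\psi(r))$, and summing over $q,r$ gives $O(M^2)$.

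Thus $\int f^2\ll M^2+\Lambda^{O(1)}\Psi^{1.02}$, which is $O(M^2)$ if $C_1$ is large. Lemmas \ref{weights}(b) and \ref{second} finish the proof.
\end{proof}

\subsection{A lemma for small values of $\psi$}
\begin{lemma}\label{small}
Suppose that $\psi\le\exp(-\ell^{14})$ on $S\subset\cQ$ and that $\mu(S)\ge1/(2\ell)$. Then $|U\cap G(S)|\gg u^2\min\{1,\mu(S)\}$.
\end{lemma}
\begin{proof}
Take $\Lambda=2L^2$. By Lemma \ref{mass} we may assume $\Psi(S)\le L^{O(1)}$. Let $\Xi$ be the set of fractions attached to elements of $\cQ$, and put $\sigma=\ell^{-11}$.

\medskip\noindent\emph{Step 1: the weights.} Order $S$ so that $\psi$ is non-decreasing. From each ordinary arc $I(q,a)$ remove all the arcs $I(r,b)$ linked to it for which $r\in S$ is later than $q$ and $h(q,r)\le2\ell^3$. Let $w_q$ be the indicator of what remains of the ordinary arcs of $q$.

This weight is admissible. Indeed, let $\xi=A/B$ be attached to $r$. Then \eqref{aligned} is soluble in $b$ exactly when $B\mid s-t$ and $s\mid g_\xi(q,a)$. The centre of $I(r,b)$ is then displaced from that of $I(q,a)$ by $(\gamma-\xi)(1/r-1/q)$, which does not depend on $a$. Also, at most $E^4$ values of $r$ are involved.

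Put $M=\sum_{q\in S}\int w_q$. We claim that
\begin{equation}\label{Mbig}
M\ge\mu(S)-O(1/L).
\end{equation}
Start from $q\in S$ and $x\in A_q^*$. If the arc of $q$ containing $x$ is ordinary and $w_q(x)=0$, move to a later denominator whose arc was responsible for removing $x$. Repeat this. We end at some $r$ for which either $w_r(x)=1$ or $x$ lies in an arc of $r$ that is not ordinary.

Since $\psi$ does not decrease along the chain, each fraction of $\Xi$ is used in a single run of consecutive moves. Leaving aside the last move, the two ends of a run are ordinary and aligned. By \eqref{divides} they are at distance at most $2\ell^3$. Hence $h(q,r)\ll\ell^4$. Two different starting denominators for the same $x$ are not neighbours, so they end at different $r$. Integrating over $x$ and using \eqref{ordinary} gives \eqref{Mbig}.

\medskip\noindent\emph{Step 2: the local energy.} Linked ordinary arcs have $h(q,r)\le2\ell^3$, so $w_qw_r$ vanishes on their intersection. By Lemma \ref{unlinked}, there is a constant $C_2$ such that the pairs $q\neq r$ with $\Delta(q,r)\le L^{-C_2}$ contribute negligibly to $\sum\langle w_q,w_r\rangle$. For all other pairs $q\ne r$, \eqref{overlap} gives
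\begin{equation}\label{crude}
\langle w_q,w_r\rangle\ll L^{C_2}\psi(q)\psi(r).
\end{equation}
Define $K(x,y)=e^{-\sigma h(x,y)}$ on $\mathbb{Q}_{>0}$. Splitting at distance $\ell^{13}$, we have
\[
\sum_{r\in S}K(q,r)\psi(r)\le\exp(2\ell^{13}-\ell^{14})+e^{-\ell^2}\Psi(S).
\]
Consequently
\begin{equation}\label{energy}
\sum_{q,r\in S}K(q,r)\langle w_q,w_r\rangle\le M+O(1/L)\ll M.
\end{equation}

By Lemma \ref{weights}(a), the pairs with $\Delta(q,r)\ge Z$ contribute at most $M^2+O(1/L)$ to $\sum\langle w_q,w_r\rangle$. We are left with the \emph{critical} pairs, those with $q\neq r$ and $L^{-C_2}<\Delta(q,r)<Z$. We shall bound their contribution by \eqref{energy}.

\medskip\noindent\emph{Step 3: the shape of a critical pair.} By \eqref{crude}, we may discard any set of critical pairs on which $\sum\psi(q)\psi(r)\le L^{O(1)}e^{-\ell^2}$.

Call a prime $p$ \emph{popular} if $\Psi_p=\sum_{q\in S,\,p\mid q}\psi(q)$ is at least $e^{-\ell^2}$. Since $\sum_p\Psi_p\le2L^2\Psi(S)$, there are at most $e^{2\ell^2}$ popular primes. Write $q=N_qm_q$, where $N_q$ is composed of popular primes and $m_q$ has no popular prime factor. Put $Y=\exp(\ell^{10})$. We discard three sets of pairs in turn.
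\begin{itemize}
\item The pairs sharing a prime that is not popular. Their weight is at most $e^{-\ell^2}\sum_p\Psi_p$.
\item The pairs with $h(N_q,N_r)>\log Y$. By \eqref{rankin} their ratios have $\lambda\le\exp(-\ell^8/3)$, so Lemma \ref{pairs} with $D=Z$ applies.
\item The pairs with $\psi(q)m_q\le Y^{-3}$, and likewise with $q,r$ exchanged. For fixed $r$ there are at most $Y^2$ possible values of $N_q$. So the sum of $\psi(q)$ over such $q$ is at most $Y^{-1}\sum_{m\le\exp(L^2)}1/m\ll L^2/Y$.
\end{itemize}
Call the remaining critical pairs \emph{good}. A good pair has $m_q\mid s$ and $m_r\mid t$, so $\psi(q)m_r<Z$ and $\psi(r)m_q<Z$. It follows that $\psi(q)m_q$ and $\psi(r)m_r$ lie in $[Y^{-3},Z^2Y^3]$, and that $m_q/m_r$ and $m_r/m_q$ are at most $ZY^3$. For $k\in\Z$ let
\[
S_k=\{q\in S:\ k\le\sigma\log(qm_q)\le k+2,\ \ \psi(q)m_q\ge e^{-1/\sigma}\}.
\]
Since $\sigma\log Y=1/\ell$, the two members of a good pair lie in a common $S_k$. Each $q$ lies in at most three of these sets.

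\medskip\noindent\emph{Step 4: reflection.} Fix $k$ and put $X=e^{(k+4)/\sigma}$. Let $F$ be convolution with the Fej\'er kernel whose multiplier is $\max\{0,1-|n|/X\}$. Let the operators $T_c$ have parameter $2\sigma$. For $q,r\in S_k$ put
\[
\beta(q,r)=K(N_q,N_r)(m_qr/X)^\sigma .
\]
We have $m_qr=(qm_q\cdot rm_r\cdot N_r/N_q)^{1/2}$. Hence $\beta(q,r)\le1$ always, and $\beta(q,r)\gg1$ for good pairs. Consider the sum of non-negative terms
\[
\Sigma_k=\sum_{q,r\in S_k}\beta(q,r)\langle w_q,T_{m_qr}Fw_r\rangle.
\]
We claim that
\begin{equation}\label{reflect}
\Sigma_k\le\Big(\sum_{q\in S_k}\int w_q\Big)^2+\sum_{q,r\in S_k}K(q,r)\langle w_q,w_r\rangle .
\end{equation}

Expand $\Sigma_k$ in Fourier series. The frequency $0$ contributes at most the first term. For $n\ne0$ we have the identity
\[
\beta(q,r)\Big(\frac{\gcd(n,m_qr)}{m_qr}\Big)^{2\sigma}=\Big(\frac{|n|}{X}\Big)^\sigma K(N_q,N_r)\,K(m_q,|n|/r).
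\]
The kernel $K$ is positive semidefinite, being a product of the kernels $p^{-\sigma|i-j|}$ on $\Z$. So there are vectors $\mathbf{v}(x)$ in a Hilbert space with inner products $K(x,y)$. Only the frequencies $|n|\le X$ occur. Each $n\neq0$ therefore contributes at most $\|\mathbf{a}_n\|\|\mathbf{b}_n\|$ in absolute value, where
\[
\mathbf{a}_n=\sum_{q\in S_k}\widehat{w_q}(n)\,\mathbf{v}(N_q)\otimes\mathbf{v}(m_q),\qquad
\mathbf{b}_n=\sum_{r\in S_k}\widehat{w_r}(n)\,\mathbf{v}(N_r)\otimes\mathbf{v}(|n|/r).
\]
The tensors in $\mathbf{a}_n$ have Gram matrix $K(q,q')$. The reflection $r\mapsto|n|/r$ is an isometry for $h$, so the tensors in $\mathbf{b}_n$ have Gram matrix $K(N_r,N_{r'})K(r,r')$. Both matrices are positive semidefinite and independent of $n$. By Parseval's identity and $\langle w_r,w_{r'}\rangle\ge0$, both $\sum_{n\neq0}\|\mathbf{a}_n\|^2$ and $\sum_{n\neq0}\|\mathbf{b}_n\|^2$ are at most the second term of \eqref{reflect}. This proves the claim.

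\medskip\noindent\emph{Step 5: conclusion.} Obtain $w_q^-$ from $w_q$ by deleting, in each set $P$, the intervals shorter than $\delta_qe^{-1/\sigma}$. The total measure lost is at most $E^5e^{-1/\sigma}\Psi(S)$, which is negligible. For $r\in S_k$ the remaining intervals have length at least $1/X$, so $Fw_r\gg w_r^-$. A good pair in $S_k$ has $\gcd(m_q,r)=1$, so Lemma \ref{weights}(c) gives
\[
\langle w_q,T_{m_qr}Fw_r\rangle=\langle T_{m_q}w_q,FT_rw_r\rangle\ge\tfrac14\langle w_q,Fw_r\rangle\gg\langle w_q^-,w_r^-\rangle .
\]
Sum \eqref{reflect} over $k$ and use \eqref{energy}. The good pairs contribute $O(M+M^2)$ to $\sum\langle w_q^-,w_r^-\rangle$. Thus $f=\sum_{q\in S}w_q^-$ satisfies $\int f^2\ll M+M^2$. By Lemma \ref{weights}(b), $\int_Uf\ge uM/2$. Now apply Lemma \ref{second} and \eqref{Mbig}.
\end{proof}

\subsection{A lemma for large values of $\psi$}
When $\psi$ is large we make no attempt to describe how neighbours overlap. We group the denominators into clusters and treat the union over each cluster as a single event.

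\begin{lemma}\label{large}
Suppose that $\psi>\exp(-\ell^{14})$ on $S\subset\cQ$ and that $\mu(S)\ge1/(2\ell)$. Then $|U\cap G(S)|\gg u^2\min\{1,\mu(S)\}$.
\end{lemma}
\begin{proof}
Take $\Lambda=\ell^{14}$ and put $R=\Lambda^{C_1}$. By Lemma \ref{mass} we may assume $\Psi(S)\le R$. Discard the $q$ with $\mu(q)<\psi(q)/(R\ell^2)$. This lowers $\mu(S)$ by at most $\ell^{-2}$. We now have
\[
\#S\le e^{2\Lambda},\qquad\mu(S)\le2R,\qquad\mu(q)\ge e^{-2\Lambda}\quad(q\in S).
\]
Write $\cB(c,\rho)=\{q\in S:h(q,c)\le\rho\}$.

\medskip\noindent\emph{Step 1: random periods.} Suppose we are given a radius $\rho\in[\Lambda,\ell^{57}]$, some centres $c\in S$, and disjoint clusters $S_c\subset\cB(c,\rho)$. The elements of a cluster are pairwise neighbours. Independently for each centre, let $\fd_c$ be the random divisor of $c$ with parameter $1/\rho$. Put
\[
G_c=\bigcup_{q\in S_c,\ \fd_c\mid q}A_q,\qquad M_c=\EE|G_c|,\qquad f=\sum_c\chi_{G_c},\qquad M=\sum_cM_c .
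\]
By \eqref{div}, each $q\in S_c$ is retained with probability at least $1/e$. The sets $A_q^*$ within a cluster are disjoint, so $M_c\ge\mu(S_c)/e$.

The set $G_c$ has period $1/\fd_c$. With $z=\exp(3\sqrt L)$ we have
\[
\PP(\fd_c\le z)\le\sum_{n\le z}\PP(\fd_c\mid n)\le z(z/c)^{1/\rho}\le e^{-\sqrt L}.
\]
Hence $\EE|U\cap G_c|\ge uM_c-O(e^{-\sqrt L})$, and so $\EE\int_Uf\ge uM-O(1/L)$. By Lemma \ref{second}, it suffices to choose the clusters so that
\begin{equation}\label{goal}
\sum_c\mu(S_c)\gg\mu(S),\qquad\sum_{c\ne c'}\EE|G_c\cap G_{c'}|\ll M+M^2 .
\end{equation}

\medskip\noindent\emph{Step 2: decay of correlations.} We claim that distinct centres satisfy
\begin{equation}\label{cov}
\EE|G_c\cap G_{c'}|=M_cM_{c'}+O\big(e^{-h(c,c')/(16\rho)}\sqrt{M_cM_{c'}}\big).
\end{equation}
Write $H=h(c,c')$. The claim is trivial if $H<16\rho$, so assume otherwise. Say $c<c'$. Put $y=\lcm(c,c')/c\ge e^{H/2}$ and $X=c\sqrt y$. Expand $|G_c\cap G_{c'}|$ by Parseval's identity. The frequency $0$ gives the main term.

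The arcs making up $G_c$ have length at least $e^{-2\rho}/c$. So $G_c$ has at most $ce^{2\rho}|G_c|$ components, and \eqref{tail} gives
\[
\sum_{|n|>X}|\widehat{\chi_{G_c}}(n)|^2\ll e^{2\rho-H/4}|G_c|\le e^{-H/8}|G_c|.
\]
By the Cauchy--Schwarz inequality, these frequencies are within the error term.

Let $0<|n|\le X$. Since $\lcm(c,c')$ divides $n\cdot\frac{c}{\gcd(n,c)}\cdot\frac{c'}{\gcd(n,c')}$, one of the two quotients is at least $y^{1/4}\ge e^{H/8}$. Let $\mathcal{N}$ be the set of such $n$ for which this holds for the first quotient. For $n\in\mathcal{N}$ we have $\PP(\fd_c\mid n)\le e^{-H/(8\rho)}$. Now $\widehat{\chi_{G_c}}(n)=0$ unless $\fd_c\mid n$, and $\fd_c$ is independent of $G_{c'}$. Therefore
\[
\EE\sum_{n\in\mathcal{N}}|\widehat{\chi_{G_c}}(n)\widehat{\chi_{G_{c'}}}(n)|\le M_c^{1/2}\Big(\sum_{n\in\mathcal{N}}\PP(\fd_c\mid n)\,\EE|\widehat{\chi_{G_{c'}}}(n)|^2\Big)^{1/2}\le e^{-H/(16\rho)}\sqrt{M_cM_{c'}}.
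\]
The remaining $n$ are treated with $c$ and $c'$ exchanged. This proves \eqref{cov}.

Call $q\in S$ \emph{light} if $\mu(\cB(q,\Lambda^4))<R^{-3}$, and \emph{heavy} otherwise. One of the two kinds carries at least half of $\mu(S)$.

\medskip\noindent\emph{Step 3: the light points carry half the mass.} We use the standard ball-growing argument on the light points. Pick a remaining point $c$. Let $k\ge0$ be least such that the remaining mass in $\cB(c,2(k+1)\Lambda)$ is at most twice the remaining mass in $\cB(c,2k\Lambda)$. The bounds on $\mu$ give $k\ll\Lambda$. Make the remaining points of the smaller ball a cluster, delete the larger ball, and repeat.

The clusters carry at least a quarter of $\mu(S)$, and we may take $\rho=\Lambda^{5/2}$. Points in different clusters have $h(q,r)>2\Lambda$, and hence $\Delta(q,r)>1$.

By \eqref{cov} and $\#S\le e^{2\Lambda}$, the pairs of centres with $h(c,c')\ge\Lambda^4/2$ contribute at most $M^2+O(1/L)$ to the second sum in \eqref{goal}. By \eqref{overlap}, the other pairs contribute
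\[
\ll\sum_{q\text{ light}}\psi(q)\,\Psi(\cB(q,\Lambda^4))\le R\cdot R\ell^2\cdot R^{-3}\le\ell^{-2}\ll M.
\]
So \eqref{goal} holds.

\medskip\noindent\emph{Step 4: the heavy points carry half the mass.} Let $q$ be heavy. As $k$ runs over $0,1,2,\dots$, the quantity $\log\mu(\cB(q,2^k\Lambda^4))$ is non-decreasing, with total increase at most $\log(2R^4)\ll\log\ell$. Let $C_3$ be a large constant. Call $k$ \emph{regular} for $q$ if
\[
\mu(\cB(q,2^{k+i}\Lambda^4))\le C_3^i\,\mu(\cB(q,2^k\Lambda^4))\qquad\text{for all }i\ge1.
\]
Working from left to right, we can cover the other values of $k$ by disjoint intervals $[k,k+i)$ for which this inequality fails. Their number is therefore $O(\log\ell/\log C_3)$. If $C_3$ is large, at least half of the $k$ with $1\le2^k\le\ell$ are regular for $q$. By averaging, one such $k$ is regular for all the points of a set $S'$ with $\mu(S')\ge\mu(S)/4$.

Put $\rho=2^k\Lambda^4\le\ell^{57}$. As centres take a maximal subset of $S'$ with mutual distances greater than $2\rho$, and put $S_c=\cB(c,\rho)$. The balls $\cB(c,2\rho)$ cover $S'$, so $\sum_c\mu(S_c)\ge\mu(S')/C_3$.

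If $h(c,c')\le2^i\rho$, then $S_{c'}\subset\cB(c,2^{i+1}\rho)\subset\cB(c',2^{i+2}\rho)$. By regularity at $c'$, the cluster $S_{c'}$ carries at least the fraction $C_3^{-i-2}$ of the mass of $\cB(c,2^{i+1}\rho)$. So for each $c$ there are at most $C_3^{i+2}$ such centres $c'$. It follows that $\sum_{c'}e^{-h(c,c')/(16\rho)}\ll1$. Now \eqref{cov} and $2\sqrt{M_cM_{c'}}\le M_c+M_{c'}$ give \eqref{goal}.
\end{proof}

\subsection{Proofs of the main results}\label{final}
\begin{proof}[Proof of Proposition \ref{key}]
Suppose that $|W(\psi,\gamma)|<1$. Then, for some $q_0$, the complement of $\bigcup_{q\ge q_0}A_q$ has measure $u>0$. Let $\cQ_j$ be the set $\cQ$ for $L=L_j$. The $q$ with $\psi(q)<q^{-2}$ have finite total mass, and $\sum_j1/\log L_j<\infty$. So there is a set $\mathcal{J}$ of large indices, all of one parity, such that
\[
\mu(\cQ_j)\ge1/\log L_j\quad(j\in\mathcal{J}),\qquad\sum_{j\in\mathcal{J}}\min\{1,\mu(\cQ_j)\}=\infty.
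\]
Let $U_j$ be the complement of the union of the $A_q$ with $q_0\le q\le\exp(\sqrt{L_j})$. It consists of at most $\exp(2\sqrt{L_j})$ arcs and has measure at least $u$. Lemma \ref{small} or Lemma \ref{large} applies to a subset of $\cQ_j$ carrying half its mass. Hence
\[
|U_j\cap G(\cQ_j)|\gg u^2\min\{1,\mu(\cQ_j)\}\qquad(j\in\mathcal{J}).
\]
These sets are pairwise disjoint, because $L_{j-2}^2=\sqrt{L_j}$. Their measures have an infinite sum, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1} and Remark \ref{nonrec}]
If the series diverges, apply Proposition \ref{key} with $A_q^*$ the union of the essential arcs of $q$.

Suppose that it converges. Every arc $I(q,a)$ meets an essential arc $I(r,b)$ with $\delta_r\ge\delta_q$, where $r$ is $q$ or a neighbour of $q$. So it lies in the concentric triple of $I(r,b)$. Moreover $r\to\infty$ as $q\to\infty$. Thus every point of $W(\psi,\gamma)$ lies in infinitely many tripled essential arcs, and the Borel--Cantelli lemma gives $|W(\psi,\gamma)|=0$.

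The sets in Remark \ref{nonrec} also satisfy the disjointness hypothesis of Proposition \ref{key}. Over each block they have the same union as the $A_q$, so the convergence part is again the Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{EV}]
Let $q<r$ be large neighbours and put $H=(\log\log r)^{60}$. Then $0<|s-t|\le e^H$, so $\|(s-t)\gamma\|\ge\exp(-H^C)$. Since $\log\log q\sim\log\log r$, we also have
\[
2\Delta(q,r)\le2e^H\max\{\psi(q),\psi(r)\}<\exp(-H^C).
\]
By \eqref{label}, $A_q\cap A_r=\emptyset$. Hence $\phi_{\psi,\gamma}(q)=q$ for all large $q$ in the support of $\psi$.
\end{proof}

\section{Proof of Theorem \ref{Main2}}
Both constructions use denominators with one prime $p$ divided out, where $p\gamma$ lies in a prescribed arc. This variant of the Duffin--Schaeffer example comes from \cite{Ra,CHPR,HR}. In part (ii) we combine it with a tensor power construction, of the kind used for sums and differences in the Kakeya problem \cite{KT}.

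\begin{proof}[Proof of (i)]
Let $\epsilon=2^{-n}$, let $y$ be large, and put $N=\prod_{p\le y}p$ and $H=\exp((2\log y)^\kappa)$. Since $\kappa<1$, the sum of $1/p$ over $H<p\le y$ exceeds $\epsilon^{-2}$ for large $y$. So there is an arc of length $\epsilon$ such that the primes $p\in(H,y]$ with $p\gamma$ in this arc have $\sum1/p\ge1/\epsilon$. For these primes put $\psi(N/p)=\epsilon/p$.

If $x\in A_{N/p}$, then $\|Nx-p\gamma\|<\epsilon$. So the union of these sets has measure at most $3\epsilon$, while $\sum_p\psi(N/p)\ge1$. No two of the denominators are neighbours for the exponent $\kappa$, because $h(N/p,N/p')>\log H\ge(\log\log N)^\kappa$.

Do this for every $n\ge1$, with $y$ growing so fast that different stages contain no neighbours, and put $\psi=0$ elsewhere. All arcs are then essential and the series diverges. But $|W(\psi,\gamma)|=0$ by the Borel--Cantelli lemma.
\end{proof}

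\begin{proof}[Proof of (ii)]
We again work in stages, with $\epsilon=2^{-n}$ at stage $n\ge2$. At each stage we shall construct finitely many sets $S_j$, satisfying the required bound on $\Delta$, with
\begin{equation}\label{stage}
\sum_j|G(S_j)|\ge\frac12,\qquad\Big|\bigcup_jG(S_j)\Big|\le4\epsilon .
\end{equation}
The first assertion then follows from the Borel--Cantelli lemma.

\medskip\noindent\emph{Step 1: unions of periodic sets that concentrate near $0$.} Let $J_0=(0,1/2)$ and $J_1=(1/2,1)$, and put
\[
\Omega=\{(x,y_1,\dots,y_k)\in\T^{k+1}:\text{for each }i,\ y_i\in J_0\text{ or }y_i+x\in J_1\}.
\]
The slice of $\Omega$ above $x$ has measure $(1-\|x\|)^k$. Fix $k$ so large that the part of $\Omega$ with $\|x\|>\epsilon$ has measure less than $\epsilon|\Omega|/2$.

Suppose we are given distinct primes $P_v$ indexed by $v\in\{0,1\}^k$. Choose integers $n_1,\dots,n_k$ with $n_i\equiv-v_i\pmod{P_v}$ for all $i$ and $v$, and let
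\[
V=\{x:(x,n_1x,\dots,n_kx)\in\Omega\}=\bigcup_v\{x:(n_i+v_i)x\in J_{v_i}\text{ for all }i\}.
\]
The curve $(x,n_1x,\dots,n_kx)$ equidistributes as $n_1$ and the ratios $n_{i+1}/n_i$ tend to infinity. So we can arrange that
\[
|V|\ge|\Omega|/2,\qquad|V\setminus[-\epsilon,\epsilon]|\le\epsilon|V|.
\]
The set indexed by $v$ has period $1/P_v$. Hence $V$ is a finite union of \emph{pieces} $\{x:\|Px-\theta\|<\eta\}$, where each $P$ is one of the $P_v$ and $0<\eta\le1/2$.

\medskip\noindent\emph{Step 2: realising $V$ with the shift $\gamma$.} By Vinogradov's theorem \cite{Vi}, the sequence $p\gamma$ is equidistributed modulo one. So for each piece and each $\eta'\in(0,\eta/2)$, we can choose a finite set of previously unused primes $p$ with $\|p\gamma-\theta\|<\eta'$ and with $\prod(1-1/p)$ as small as we wish. Let $N$ be any common multiple of the chosen primes, and put
\[
\psi(NP/p)=(\eta-\eta')/p .
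\]
Then $A_{NP/p}\subset\{x:\|NPx-\theta\|<\eta\}$.

Conversely, condition on a value of $NPx$ within $\eta-2\eta'$ of $\theta$. By the Chinese remainder theorem, the points $(NP/p)x$ are then independent, each uniform over $p$ values. One of these values lies within $(\eta-\eta')/p$ of $\gamma$. So the sets $A_{NP/p}$ cover $\{x:\|NPx-\theta\|<\eta\}$ apart from measure at most $4\eta'+\prod(1-1/p)$. Treating all the pieces in this way, with choices that do not depend on $N$, we obtain a finite set $S$ of denominators with
\[
G(S)\subset\{x:Nx\in V\},\qquad|G(S)|\ge|V|/2 .
\]

\medskip\noindent\emph{Step 3: repetition.} Repeat Steps 1 and 2, with the same $k$ and with fresh primes, to obtain sets $V_j$ and $S_j$. Stop as soon as the sum of the $|V_j|$ in this stage lies in $[1,2]$. Use one value of $N$ for the whole stage, chosen at the end. Then \eqref{stage} holds.

If $q=NP/p\in S_j$ and $r=NP'/p'\in S_i$ with $i<j$, then $s=Pp'$, so $\Delta(q,r)\ge Pp'\psi(r)$. This is at least $j$ if the primes $P_v$ used for $V_j$ are large enough. If $r$ belongs to an earlier stage, then $\Delta(q,r)\ge q\delta_r\ge j$ provided that $N$ is large enough. This completes the construction.

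\medskip
Finally, replace \eqref{nbr} by $\Delta(q,r)\le C$. For $j>C$, no element of $S_j$ then has a neighbour in the support of $\psi$ outside $S_j$. So the tripled essential arcs of $S_j$ cover $G(S_j)$. The series therefore diverges, although $|W(\psi,\gamma)|=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHR} D. Allen, M. Hauke-Treuer and F. A. Ram\'irez, \emph{The inhomogeneous Khintchine theorem in dimension two}, arXiv:2605.19582.

\bibitem{BHV} V. Beresnevich, M. Hauke and S. Velani, \emph{Borel--Cantelli, zero-one laws and inhomogeneous Duffin--Schaeffer}, preprint, (2024).

\bibitem{Ca} P. A. Catlin, \emph{Two problems in metric Diophantine approximation I}, J. Number Theory \textbf{8}, (1976), 282--288.

\bibitem{CHPR} S. Chow, M. Hauke, A. Pollington and F. A. Ram\'irez, \emph{General Duffin--Schaeffer-type counterexamples in Diophantine approximation}, arXiv:2504.16565.

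\bibitem{CT} S. Chow and N. Technau, \emph{Littlewood and Duffin--Schaeffer-type problems in Diophantine approximation}, Mem. Amer. Math. Soc. \textbf{296}, (2024).

\bibitem{DS} R. Duffin and A. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. \textbf{8}, (1941), 243--255.

\bibitem{GW} B. Green and A. Walker, \emph{Extremal problems for GCDs}, arXiv:2012.02078.

\bibitem{HMP} M. Hauke-Treuer, J. Maynard and A. Pollington, \emph{Counterexamples to the inhomogeneous Duffin--Schaeffer conjecture}, preprint, (2026).

\bibitem{HL} Y. He and L. Liao, \emph{Counterexamples to the inhomogeneous Duffin--Schaeffer conjecture for a residual set of shifts}, arXiv:2609.30870.

\bibitem{HR} S. M. Hesseling and F. A. Ram\'irez, \emph{Duffin--Schaeffer examples, real residue systems, and Bohr-set primes}, arXiv:2602.23511.

\bibitem{KT} N. H. Katz and T. Tao, \emph{Bounds on arithmetic projections, and applications to the Kakeya conjecture}, Math. Res. Lett. \textbf{6}, (1999), 625--630.

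\bibitem{Kh} A. Khintchine, \emph{Einige S\"atze \"uber Kettenbr\"uche, mit Anwendungen auf die Theorie der Diophantischen Approximationen}, Math. Ann. \textbf{92}, (1924), 115--125.

\bibitem{KM} D. Koukoulopoulos and J. Maynard, \emph{On the Duffin--Schaeffer conjecture}, Ann. of Math. \textbf{192}(1), (2020), 251--307.

\bibitem{OAI} OpenAI, \emph{The weak inhomogeneous Duffin--Schaeffer conjecture}, preprint, 25 September 2026, \texttt{github.com/openai/math}.

\bibitem{Ra} F. A. Ram\'irez, \emph{Counterexamples, covering systems, and zero-one laws for inhomogeneous approximation}, Int. J. Number Theory \textbf{13}(3), (2017), 633--654.

\bibitem{Sch} W. M. Schmidt, \emph{Metrical theorems on fractional parts of sequences}, Trans. Amer. Math. Soc. \textbf{110}, (1964), 493--518.

\bibitem{Sz} P. Sz\"usz, \emph{\"Uber die metrische Theorie der Diophantischen Approximation}, Acta Math. Acad. Sci. Hungar. \textbf{9}, (1958), 177--193.

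\bibitem{Vi} I. M. Vinogradov, \emph{The method of trigonometrical sums in the theory of numbers}, Interscience, London, (1954).

\bibitem{Yu} H. Yu, \emph{On the metric theory of inhomogeneous Diophantine approximation: an Erd\H{o}s--Vaaler type result}, J. Number Theory \textbf{224}, (2021), 243--273; arXiv:2004.05929.
\end{thebibliography}
\end{document}
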